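\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide,hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{example}{Example}

\title{Non-uniqueness and uniqueness for the mean curvature flow\\ on sub-Riemannian manifolds}
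\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the level-set equation for the motion by horizontal mean curvature on a general sub-Riemannian manifold. Whether its viscosity solutions are unique has been an open question, and we answer it in the negative. For a smooth equiregular structure of step two on the four-dimensional torus, a single smooth initial datum gives rise to a continuum of continuous viscosity solutions. In the opposite direction, we prove the comparison principle on every contact manifold, whatever the metric, and for arbitrary vector fields when one of the two functions is Lipschitz. Four is thus the smallest dimension in which uniqueness can fail for an equiregular structure. Both arguments compare two solutions in the metric generated by the principal part of the equation.
\end{abstract}

\section{Introduction}

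Interfaces driven by their own curvature appear in grain growth, in phase separation and in image processing. They develop singularities in finite time, so a weak description of their motion is needed. The level-set method of \cite{ES91,CGG91} represents the interface as the zero set of a viscosity solution of a degenerate parabolic equation. Its main merit is that this solution is unique, in Euclidean space as well as on closed Riemannian manifolds \cite{Il92}.

In some models, such as those for perceptual completion in the visual cortex \cite{CS06}, motion is allowed only along a prescribed family of vector fields. The ambient geometry is then sub-Riemannian and the velocity is the horizontal mean curvature. The level-set equation becomes singular at the \emph{characteristic points}, where all the vector fields are tangent to the interface. Such points occur on perfectly smooth surfaces, and they obstruct the classical uniqueness proofs.

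Solutions were constructed in \cite{CC09} on Carnot groups and in \cite{DDR10} for general H\"ormander vector fields. The uniqueness results that we know of all use a group structure. In \cite{CC09} the comparison principle is proved for graphs over a Carnot group and for specially ordered data, and in \cite{FLM14} for axisymmetric surfaces in the Heisenberg group. Carnot groups of step two and the roto-translation group are treated in \cite{BC19}, with a different convention at characteristic points; see \cite{KLZZ} for a discussion, and \cite{BFF26,CNP26} for recent work in the Heisenberg group. For the general structures of \cite{DDR10} the uniqueness problem, recalled in the introduction of \cite{BC19}, has to our knowledge remained open.

Our purpose is to settle it. The starting point is the treatment by Collet and Kraaij \cite[Sect.~4]{CK18} of the Hamiltonian $-bx^kp+axp^2$, which is singular at $x=0$. Following \cite{DFL11}, they compare two solutions by means of the distance $|\sqrt x-\sqrt y|$ generated by the quadratic part of the Hamiltonian. With this choice the most singular terms cancel identically and never have to be estimated. We apply the same principle twice to a second order equation: we measure the gap between two interfaces by their intrinsic area, and we penalize the horizontal displacement between two doubled variables. The outcome is the following.

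\begin{itemize}
\item Uniqueness fails in general. It fails for continuous solutions with a smooth datum, on a closed manifold, for a smooth distribution of constant rank and step two. The solutions have different zero sets, each of measure zero, so this is not the familiar fattening of a level set.
\item The comparison principle holds whenever the distribution has enough symmetries. These need not preserve the metric, so all contact manifolds are covered. With no assumption on the vector fields, it holds if one of the two functions is Lipschitz.
\end{itemize}

Several other ideas are borrowed. The counterexample hides inside the curvature flow a first order phenomenon found by Beck \cite{Be73}, and used for transport equations in \cite{CL83}: a continuous velocity field that vanishes on a Cantor set can generate many flows. Our initial surfaces resemble, near their characteristic sets, the minimal surfaces of \cite{Pa04,CHY07}. The logarithmic profile of our penalization is in the spirit of \cite{YW71}.

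Section~\ref{sect:model} describes the equation and states the theorems. The counterexample is constructed in Section~\ref{sect:proofs}, and the comparison principle is proved in Section~\ref{sect:comparison}. The standard tools we need are stated in Appendix~\ref{app:tools}, while Appendix~\ref{app:cantor} contains the computations involving the Cantor set.

\section{Model and main results}\label{sect:model}

\subsection{Notation and definitions}

Let $M$ be a smooth manifold without boundary and let $X=(X_1,\dots,X_m)$ be smooth vector fields on $M$. They need not be linearly independent, so every sub-Riemannian structure can be described in this way. For $h\in\bR^m$ we set $hX=\sum_ih_iX_i$, and $e^{hX}$ denotes the time-one flow of this field. The horizontal gradient and Hessian of a function $\varphi$ are
\[
X\varphi=(X_i\varphi)_i,\qquad X^2\varphi=\tfrac12\left(X_iX_j\varphi+X_jX_i\varphi\right)_{i,j}.
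\]

\begin{definition}
The system $X$ is \emph{equiregular} if, for each $j$, the brackets of length at most $j$ span a subbundle of $TM$, which equals $TM$ for large $j$. The least such $j$ is the \emph{step}. The system is \emph{contact} if $X_1,\dots,X_m$ span a contact distribution.
\end{definition}

We write $\bT=\bR/2\pi\bZ$. The letter $C$ denotes constants that may change from line to line.

\subsection{Description of the model}

Given a smooth map $b:M\to\bR^m$, we consider the equation
\begin{equation}\label{eq:mcf}
\partial_tu=F(Xu,X^2u)+\ip{b}{Xu},\qquad F(p,A)=\tr A-\frac{\ip{Ap}{p}}{|p|^2}.
\end{equation}
The choice $b=0$ gives the equation of \cite{CC09,DDR10}. If $b_i=\dv X_i$ for some smooth volume, the right-hand side is $|Xu|$ times the divergence of the horizontal unit normal, that is, times the mean curvature associated with that volume. For $p\ne0$, the number $F(p,A)$ is the trace of $A$ on $p^\perp$. At $p=0$ the semicontinuous envelopes of $F$ are
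\[
F^*(0,A)=\max_{|p|=1}F(p,A),\qquad F_*(0,A)=\min_{|p|=1}F(p,A).
\]

\begin{definition}
An upper semicontinuous function $u$ is a \emph{subsolution} of \eqref{eq:mcf} if, for every smooth $\varphi$, we have $\partial_t\varphi\le F^*(X\varphi,X^2\varphi)+\ip{b}{X\varphi}$ at the local maxima of $u-\varphi$ with $t>0$. \emph{Supersolutions} are defined symmetrically, using $F_*$. A \emph{viscosity solution} is a continuous function with both properties.
\end{definition}

\subsection{Non-uniqueness and comparison}

Let $K$ be the $2\pi$-periodic extension of the middle-thirds Cantor set in $[0,1]$. Put $g=0$ on $K$ and
\begin{equation}\label{eq:g}
g(z)=\exp\left(-(z-z_-)^{-1/4}-(z_+-z)^{-1/4}\right)
\end{equation}
on each component $(z_-,z_+)$ of $\bR\setminus K$. This function is smooth, see Lemma~\ref{lem:cantor}. On $\bT^4$, with coordinates $(x,y,s,z)$, we define
\begin{equation}\label{eq:fields}
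X_1=\partial_x,\qquad X_2=\cos x\,\partial_y+\sin x\,\partial_z,\qquad X_3=\partial_s+g(z)\,\partial_z.
\end{equation}
Together with $[X_1,X_2]=-\sin x\,\partial_y+\cos x\,\partial_z$, these fields form a basis at every point. Hence the system is equiregular of step two.

\begin{theorem}[Non-uniqueness]\label{thm:nonuniq}
Let $X$ be given by \eqref{eq:fields}, and let either $b=0$ or $b_i=\dv X_i$ with respect to Lebesgue measure. There is a family $\{u^\tau\}_{\tau>0}$ of viscosity solutions of \eqref{eq:mcf}, continuous on $\bT^4\times[0,\infty)$, with the following properties.
\begin{enumerate}[(a)]
\item For every $\tau$ we have $u^\tau(\cdot,0)=\sin(z-\sin^2x)$.
\item If $\tau\ne\tau'$ and $T>0$, the zero sets of $u^\tau$ and $u^{\tau'}$ in $\bT^4\times[0,T]$ are different. All their time slices have Lebesgue measure zero.
\item Each $u^\tau$ is a locally uniform limit of smooth solutions, with the same datum, for systems of vector fields that converge to $X$ in $C^\infty$.
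\end{enumerate}
\end{theorem}

\begin{remark*}
By (c), uniqueness cannot be restored by any other notion of solution that admits these smooth solutions and is stable under smooth perturbations of the fields. The example can also be placed in $\bR^4$, with a datum that is constant outside a compact set; see Remark~\ref{rem:euclid}.
\end{remark*}

We turn to the positive results. The first of them requires symmetries of the distribution.

\begin{assumption}\label{ass:sym}
Every tangent vector of $M$ is the value of a smooth vector field $V$ on $M$ such that $[V,X_i]=\sum_jc_{ij}X_j$ for all $i$, with $c_{ij}\in C^\infty(M)$.
\end{assumption}

\begin{example}
If $X$ spans a subbundle $D$, the condition on $V$ says that its flow preserves $D$, and the metric plays no role. The assumption is then trivial when $D=TM$. It holds when $D$ is contact, because contact Hamiltonians supported in a Darboux chart generate contact vector fields with any prescribed value at a given point.
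\end{example}

\begin{theorem}[Comparison principle]\label{thm:comp}
Let $O\subseteq M$ be open and relatively compact. Let $u$ and $-v$ be upper semicontinuous on $\overline O\times[0,T]$, with $u$ a subsolution and $v$ a supersolution of \eqref{eq:mcf} in $O\times(0,T)$. Suppose that
\begin{enumerate}[(I)]
\item Assumption~\ref{ass:sym} holds, or
\item one of $u,v$ is Lipschitz in space for some Riemannian metric, uniformly in time.
\end{enumerate}
If $u\le v$ on $(\overline O\times\{0\})\cup(\partial O\times[0,T))$, then $u\le v$ on $O\times[0,T)$.
\end{theorem}

In particular, none of the solutions $u^\tau$ is Lipschitz. Combining the two theorems, we locate the dimension at which well-posedness breaks down.

\begin{theorem}[Well-posedness and critical dimension]\label{thm:wp}
Let $M$ be compact. Suppose that $X$ is contact, or equiregular with $\dim M\le3$, or more generally that it satisfies Assumption~\ref{ass:sym}. Then \eqref{eq:mcf} has exactly one viscosity solution on $M\times[0,\infty)$ for each datum in $C(M)$. In every dimension $d\geq4$, uniqueness fails for some equiregular system of step two on $\bT^d$.
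\end{theorem}

Our example uses the flatness of $g$ on $K$. We make no claim about the uniqueness of continuous solutions for general real-analytic fields.

\section{Proofs}\label{sect:proofs}

\subsection{Proof of Theorem~\ref{thm:nonuniq}}

The two choices of $b$ are $b=(0,0,kg'(z))$ with $k\in\{0,1\}$, and we treat them together. We look for solutions whose level sets are graphs $z=w(x,t)$. The argument has three steps:
\begin{enumerate}[(a)]
\item we replace $g$ by positive functions $g_n$ depending on $\tau$, and estimate the graphs uniformly in $n$;
\item we show that distinct graphs do not collide in the limit, which yields a continuous solution;
\item we recover $\tau$ from the motion of a single limiting graph.
\end{enumerate}

\subsubsection{Preliminaries: the equation for graphs}

For a function $U(x,z,t)$ we have $|XU|^2=U_x^2+G^2U_z^2$, where
\[
G(x,z):=\sqrt{\sin^2x+g(z)^2}.
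\]
This quadratic form generates the metric $\dd x^2+G^{-2}\dd z^2$, whose area element is $G^{-1}\dd x\,\dd z$. Where $G>0$, we have $GG_x=\sin x\cos x$ and $GG_z=gg'$. Therefore
\begin{equation}\label{eq:Gid}
|G_x|\le1,\qquad |G_z|\le|g'|,\qquad GG_{xz}+G_xG_z=0,\qquad GG_{zz}=(gg')'-G_z^2.
\end{equation}

Take $U=z-w(x,t)$. Then $XU=(-w_x,\sin x,g)$, and the only non-zero second derivatives are
\[
X_1X_1U=-w_{xx},\qquad X_1X_2U=\cos x,\qquad X_2X_3U=g'\sin x,\qquad X_3X_3U=gg'.
\]
On the graph, equation \eqref{eq:mcf} thus reads
\begin{equation}\label{eq:graph}
w_t=\frac{G^2w_{xx}-Gw_x(G_x+G_zw_x)}{G^2+w_x^2}-kGG_z.
\end{equation}
Here and below, $G$ and its partial derivatives are evaluated at $(x,w(x,t))$. Equivalently,
\begin{equation}\label{eq:cons}
\frac{w_t}{G}=\theta_x-kG_z,\qquad\text{with}\quad q:=\frac{w_x}{G},\quad\theta:=\arctan q.
\end{equation}
Note that $F(cp,cA+p\otimes e+e\otimes p)=cF(p,A)$ for $c\neq0$ and $e\in\bR^m$. Hence, if $g>0$, a smooth function $U(x,z,t)$ with $U_z>0$ solves \eqref{eq:mcf} as soon as all its level sets are graphs solving \eqref{eq:graph}. None of these computations uses the particular form of $g$.

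\paragraph{Heuristics.} Consider a graph with a minimum of height $\zeta(t)$ at $x=0$. By \eqref{eq:cons}, the intrinsic area under the graph near $x=0$ grows at a rate of order one. Since $\int G^{-1}\dd x\approx\log(1/g)$, we expect $\dot\zeta\approx1/\log(1/g(\zeta))$. The logarithm turns the smooth function $g$ into a velocity of order $\dist(\zeta,K)^{1/4}$, which is not Lipschitz. The minimum crosses $K$ in finite time, and nothing prescribes how much of that time is spent on $K$. We impose this waiting time by letting the approximations concentrate an extra area $\tau$ on the Cantor set. We now give the rigorous argument.

\subsubsection{Approximation and uniform estimates}

Fix $\tau>0$; constants may depend on it. Let $K_n$ be the periodic extension of the union of the $2^n$ intervals of length $3^{-n}$ in the construction of the Cantor set, and let $\mu$ be the periodic extension of the Cantor measure. Define
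\[
\eps_n:=e^{-\tau(3/2)^n},\qquad g_n:=g\,\mathbf 1_{\bR\setminus K_n}+\eps_n,\qquad G_n:=\sqrt{\sin^2x+g_n(z)^2}.
\]
The next lemma is proved in Appendix~\ref{app:cantor}.

\begin{lemma}\label{lem:cantor}
The functions $g$ and $g_n$ are smooth, all derivatives of $g$ vanish on $K$, and $g_n\to g$ in $C^\infty$. On the strip $[0,\frac\pi2]\times\bR$ we have the vague convergence
\[
\nu_n:=\frac{\dd x\,\dd z}{G_n}\ \longrightarrow\ \nu:=\frac{\dd x\,\dd z}{G}+\tau\,\delta_0\otimes\mu.
\]
Moreover, $\nu([0,\frac\pi2]\times I)\le C|I|^{1/4}$ for every interval $I$ of length at most one.
\end{lemma}

For $\lambda\in\bR$, let $w^n_\lambda$ be the periodic solution of \eqref{eq:graph}, with $G_n$ in place of $G$, that starts from $\lambda+\sin^2x$. By uniqueness it is even and $\pi$-periodic in $x$. In particular,
\begin{equation}\label{eq:neumann}
\theta=0\qquad\text{at } x=0 \text{ and at } x=\tfrac\pi2.
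\end{equation}
Since $g_n'(0)=0$, the function $w\equiv0$ is a solution as well.

\begin{lemma}\label{lem:apriori}
The solutions $w^n_\lambda$ exist for all times. For each $T$ there is $C$, independent of $n$ and $\lambda$, such that for $t,t'\in[0,T]$
\begin{equation}\label{eq:apriori}
|q|\le C,\qquad |w^n_\lambda(x,t)-w^n_\lambda(x',t')|\le C\left(|x-x'|+|t-t'|^{1/2}\right).
\end{equation}
\end{lemma}

\begin{proof}
We drop the indices. By \eqref{eq:Gid} and Lemma~\ref{lem:cantor}, we have $|GG_{zz}|\le C_0$ with $C_0$ independent of $n$. Put $V=w_t/G$. Differentiating $q=w_x/G$ in time, the terms containing $G_z$ cancel and we get $q_t=V_x+VG_x/G$. Inserting \eqref{eq:cons} and using the third relation in \eqref{eq:Gid}, we obtain
\[
q_t=\theta_{xx}+\frac{G_x}{G}\,\theta_x-kGG_{zz}\,q.
\]
Initially $|q|\le2$, so the maximum principle gives $|q|\le2e^{C_0t}$. Hence $w_x=Gq$ is bounded. Equation \eqref{eq:graph} now takes the form $w_t=(1+q^2)^{-1}w_{xx}+B$, with $|B|\le C$ by \eqref{eq:Gid}. For $r\in(0,1]$ and $t\ge t'$, we compare $w$ with the functions
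\[
w(x',t')\pm C\left(r+\frac{(x-x')^2+3(t-t')}{r}\right).
\]
The choice $r=\min\{1,|t-t'|^{1/2}\}$ gives \eqref{eq:apriori}. Global existence follows from (P1) in Appendix~\ref{app:tools}.
\end{proof}

We pass to a subsequence along which $w^n_\lambda\to w_\lambda$ locally uniformly, for every $\lambda\in2\pi\bQ$.

\subsubsection{Intrinsic area and absence of collisions}

Let $(w_-^n,w_+^n)$ be either the pair $(w^n_{\lambda},w^n_{\lambda'})$, with $\lambda<\lambda'$ in $2\pi\bQ$, or the pair $(0,w_0^n)$. Denote its limit by $(w_-,w_+)$. We have $w_-^n\le w^n_+$, and initially $w_+^n-w_-^n\ge c\sin^2x$ for some $c>0$.

The linear equation for $w_+^n-w_-^n$ has coefficients that blow up with $n$. As in \cite{CK18}, we therefore measure the gap in the metric generated by the equation. For $x\in[0,\frac\pi2]$, set
\[
S_n(x,t):=\int_0^x\int_{w_-^n(x',t)}^{w_+^n(x',t)}\frac{\dd z\,\dd x'}{G_n(x',z)}.
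\]
The measure $\nu$ charges neither graphs of continuous functions nor the lines $\{x\}\times\bR$ with $x>0$. Thus Lemma~\ref{lem:cantor} and the uniform convergence of the graphs give, for $x>0$,
\begin{equation}\label{eq:Slimit}
S_n(x,t)\to S(x,t):=\nu\left(\{(x',z):0\le x'\le x,\ w_-(x',t)\le z\le w_+(x',t)\}\right).
\end{equation}

\begin{lemma}\label{lem:area}
Fix $T>0$ and put $\tilde S_n=e^{C_0t}S_n$. There are constants $\alpha_0,c_0>0$, independent of $n$, such that the following holds for $t\le T$.
\begin{enumerate}[(a)]
\item We have $|\partial_tS_n(\frac\pi2,t)|\le C_0S_n(\frac\pi2,t)$.
\item We have $\cL_n\tilde S_n\ge0$, where $\cL_n=\partial_t-\alpha_n(\partial_x^2+\beta_n\partial_x)$. Here $\alpha_n(x,t)\in[\alpha_0,1]$, and $\beta_n(x,t)\ge0$ is an average of $\sin x\cos x/G_n(x,z)^2$ over $z\in[w^n_-(x,t),w^n_+(x,t)]$.
\item We have $\tilde S_n(x,t)\ge c_0x^3$.
\end{enumerate}
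\end{lemma}

\begin{proof}
We drop the index $n$. By \eqref{eq:cons} and \eqref{eq:neumann},
\begin{equation}\label{eq:St}
S_t=\theta_+-\theta_--k\int_0^x\left[G_z(x',w_+)-G_z(x',w_-)\right]\dd x'.
\end{equation}
Since $|G_{zz}|\le C_0/G$, the integral is at most $C_0S$ in absolute value. At $x=\frac\pi2$ this proves (a). Next,
\[
S_x=\int_{w_-}^{w_+}\frac{\dd z}{G},\qquad S_{xx}=q_+-q_--\int_{w_-}^{w_+}\frac{G_x}{G}\,\frac{\dd z}{G}=q_+-q_--\beta S_x,
\]
with $\beta$ as in the statement. The mean value theorem and \eqref{eq:apriori} give $\theta_+-\theta_-=\alpha(q_+-q_-)$ with $\alpha\in[\alpha_0,1]$. Substituting in \eqref{eq:St} proves (b).

For small $c_0$, the inequality in (c) holds at $t=0$, because $G_n\le3$. It is trivial at $x=0$, and it persists at $x=\frac\pi2$ by (a). Since $\cL(x^3)\le0$, the maximum principle concludes the proof.
\end{proof}

\begin{proposition}\label{prop:nocollision}
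We have $w_-(x,t)<w_+(x,t)$ for all $x$ and all $t>0$.
\end{proposition}

\begin{proof}
Suppose that $w_-(x_0,t_0)=w_+(x_0,t_0)=z_0$ with $t_0>0$.

\smallskip
\emph{Case $G(x_0,z_0)>0$.} By (P2), the limits $w_\pm$ are smooth solutions of \eqref{eq:graph} near $(x_0,t_0)$, and also on $(0,\pi)\times(0,\infty)$. By (P3) they agree near $x_0$ at time $t_0$, and hence, by periodicity, at a point of $(0,\pi)\times\{t_0\}$. Using (P3) again, they agree on $(0,\pi)\times(0,t_0]$. This contradicts the initial condition.

\smallskip
\emph{Case $G(x_0,z_0)=0$.} Now $z_0\in K$ and we may take $x_0=0$. From \eqref{eq:apriori} we get
\begin{equation}\label{eq:near}
|w_\pm(x,t)-z_0|\le C\left(x+(t_0-t)^{1/2}\right),\qquad x\geq 0,\ t\le t_0.
\end{equation}
Lemma~\ref{lem:cantor} then yields, for small $x>0$,
\begin{equation}\label{eq:upper}
S(x,t_0)\le Cx^{1/4}.
\end{equation}
We contradict this bound with a barrier. For $0<r<x_1<1$, consider
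\[
H(x,t):=x^{1/8}-r^{1/8}-(t_0-t)\qquad\text{on }[r,x_1]\times[0,t_0].
\]
Where $H>0$, we have $t_0-t<x^{1/8}$. By \eqref{eq:near}, for all large $n$ depending on $r$, at such points $|w^n_\pm-z_0|\le Cx^{1/16}$ and $\eps_n\le x^2$. Since $g$ is flat at $z_0$, we have $g(z)\le C|z-z_0|^{32}$. It follows that $g_n\le g+\eps_n\le Cx^2$ between the two graphs, and so $x\beta_n\ge1-Cx^2$. These constants do not depend on $r$ or $x_1$.

Choose $x_1$, independently of $r$, so small that
\[
Cx_1^2\le\tfrac1{16},\qquad \alpha_0x_1^{-15/8}>128,\qquad x_1^{1/8}<t_0.
\]
Then, where $H>0$,
\[
\cL_nH=1-\tfrac18\alpha_nx^{-15/8}\left(x\beta_n-\tfrac78\right)\le1-\tfrac{\alpha_0}{128}\,x^{-15/8}<0.
\]
Let $c_1=c_0x_1^3$. We have $H\le0$ for $x=r$ and for $t=0$. For $x=x_1$, Lemma~\ref{lem:area}(c) gives $c_1H\le c_1\le\tilde S_n$. A positive maximum of $c_1H-\tilde S_n$ would therefore be attained off the parabolic boundary, at a point where $H>0$. At that point $\cL_n(c_1H-\tilde S_n)<0$, which is impossible at a maximum.

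Hence $\tilde S_n(x,t_0)\ge c_1(x^{1/8}-r^{1/8})$. Letting first $n\to\infty$ and then $r\to0$, we find $S(x,t_0)\ge c_1e^{-C_0t_0}x^{1/8}$ for $0<x\le x_1$. This contradicts \eqref{eq:upper}.
\end{proof}

\subsubsection{Construction of the solutions and identification of $\tau$}

\paragraph{Passage to the limit.} By (P1), the solution $w^n_\lambda$ depends smoothly on $\lambda$. The derivative $\partial_\lambda w^n_\lambda$ is positive, as it solves a linear parabolic equation with datum $1$. Moreover, $w^n_{\lambda+2\pi}=w^n_\lambda+2\pi$. The relation $U_n(x,w^n_\lambda(x,t),t)=\lambda$ thus defines a smooth function with
\[
\partial_zU_n>0,\qquad U_n(x,z+2\pi,t)=U_n(x,z,t)+2\pi,\qquad U_n(x,z,0)=z-\sin^2x.
\]
It is a classical solution of \eqref{eq:mcf} for the fields $X^n$ and the drift $b^n$ obtained by replacing $g$ with $g_n$.

The function $u_n=\sin U_n$ is smooth on $\bT^4\times[0,\infty)$ and solves the same equation where $\cos U_n\ne0$. At the remaining points $\partial_tu_n=0$ and $X^nu_n=0$, and the horizontal Hessian $A$ of $u_n$ is a multiple of $X^nU_n\otimes X^nU_n$. There $F_*(0,A)\le F(X^nU_n,A)=0\le F^*(0,A)$. Hence $u_n$ is a viscosity solution.

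By \eqref{eq:apriori}, the $U_n$ are locally uniformly bounded. Suppose that their lower and upper relaxed limits differ at a point $(x,z,t)$, and pick $\lambda<\lambda'$ in $2\pi\bQ$ strictly between the two values. By the monotonicity of $U_n$ in $z$, we obtain $z\le w_\lambda(x,t)$ and $z\ge w_{\lambda'}(x,t)$. This contradicts Proposition~\ref{prop:nocollision} if $t>0$, and the initial condition if $t=0$.

Therefore $U_n$ converges locally uniformly to a continuous function $U^\tau$, non-decreasing in $z$. By (V1), the function $u^\tau:=\sin U^\tau$ is a viscosity solution. This proves statements (a) and (c).

\paragraph{The zero sets are negligible.} For every positive $\lambda\in2\pi\bQ$, the set $\{U^\tau(\cdot,t)=0\}$ lies between the graphs of $w_{-\lambda}$ and $w_\lambda$. For this pair, Lemma~\ref{lem:area}(a) and \eqref{eq:Slimit} give $S(\frac\pi2,t)\le e^{C_0t}S(\frac\pi2,0)$, and the right-hand side vanishes as $\lambda\to0$. Since $G$ is bounded, and $U^\tau$ is even and $\pi$-periodic in $x$, the set has Lebesgue measure zero. The same argument applies to every level in $\pi\bZ$.

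\paragraph{The zero set determines $\tau$.} We now write $w^\tau$ for the limit $w_0$, so that $U^\tau=0$ on its graph. Integrate \eqref{eq:St} in time, at $x=\frac\pi2$, for the pair $(0,w_0^n)$. We have $\partial_zG_n(x,0)=0$, and the functions $\partial_zG_n$ are uniformly bounded and converge locally uniformly for $x>0$. By \eqref{eq:Slimit} and dominated convergence,
\begin{equation}\label{eq:tau}
\tau\,\mu\big([0,w^\tau(0,t)]\big)=-\int_0^{\pi/2}\!\!\int_{\sin^2x}^{w^\tau(x,t)}\frac{\dd z\,\dd x}{G(x,z)}-k\int_0^t\!\!\int_0^{\pi/2}G_z\big(x,w^\tau(x,t')\big)\,\dd x\,\dd t'.
\end{equation}
Proposition~\ref{prop:nocollision}, applied to the same pair, gives $w^\tau(0,t)>0$ for $t>0$. Hence $\mu([0,w^\tau(0,t)])>0$, and \eqref{eq:tau} expresses $\tau$ in terms of the restriction of $w^\tau$ to any time interval $[0,T]$.

Suppose that $u^\tau$ and $u^{\tau'}$ have the same zero set up to time $T$. On the graph of $w^\tau$, the continuous function $U^{\tau'}$ takes values in $\pi\bZ$ and vanishes at $t=0$, so it vanishes up to time $T$. By monotonicity, $U^{\tau'}=0$ on the whole region between $w^\tau$ and $w^{\tau'}$. At each time this region has measure zero, so the two continuous graphs coincide. By \eqref{eq:tau}, $\tau=\tau'$. This proves (b). \qed

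\begin{remark}\label{rem:euclid}
To obtain an example in $\bR^4$, identify $\bT^3\times\{|z|<4\pi\}$ with a tubular neighbourhood of an embedded three-torus. Multiply the fields \eqref{eq:fields} by a cut-off equal to one for $|z|\le3\pi$. Add the four coordinate fields of $\bR^4$, multiplied by a smooth function that vanishes exactly on $\{|z|\le\frac52\pi\}$. The resulting system satisfies H\"ormander's condition on $\bR^4$.

Now replace the sine by a smooth non-decreasing function $f$, with $f(\lambda)=\lambda$ near $0$ and $f'=0$ outside $[-1,1]$. The constant solutions $\pm2\pi$ confine $w^n_{\pm1}$, so $f(U_n)$ is constant for $z\ge2\pi$ and for $z\le-2\pi$. It extends by constants to the two sides of the torus. The argument above shows that the functions $f(U^\tau)$ are distinct solutions with a common smooth datum, constant outside a compact set.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:wp}}

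An equiregular system in dimension at most three either spans $TM$ or is contact. So Assumption~\ref{ass:sym} holds in all the cases listed. Theorem~\ref{thm:comp} with $O=M$ gives uniqueness, and shows that the solution map is a contraction for the supremum norm.

If $u_0$ is smooth and $C$ is large, then $u_0-Ct$ is a subsolution and $u_0+Ct$ is a supersolution, and (V2) provides a solution. Continuous data are reached by approximation, using the contraction property and (V1).

For $d\ge4$, we add to \eqref{eq:fields} the coordinate fields of $\bT^{d-4}$. The functions $u_n$ do not depend on the new variables and remain solutions. By (V1), so do their limits $u^\tau$. \qed

\section{The comparison principle in the presence of characteristic points}\label{sect:comparison}

When the variables are doubled, the horizontal gradients at the two points are in general different. Near a characteristic point both are small, and their directions, on which $F$ depends, may be unrelated. We therefore join the two points in two moves. The first one is horizontal. It rotates the gradient by an explicit orthogonal matrix, along which the second order terms cancel. The second one is a Riemannian geodesic, which must hardly change the direction of the gradient. Each move has its own penalization function.

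Given a Riemannian metric on a neighbourhood of $\overline O$, let $\rho(x,x')=\frac12\min\{1,\dist(x,x')\}^2$. Near the diagonal, $\rho$ is smooth and vanishes to second order. Hence, in a chart and with $r=\dist(x,x')$ small,
\begin{equation}\label{eq:rho}
|D_x\rho+D_{x'}\rho|\le Cr^2,\qquad D^2\rho\big[(e,e'),(e,e')\big]\le C\left(r^2|e|^2+|e-e'|^2\right).
\end{equation}
In case (II) we use any metric. In case (I) we use the one provided by the next lemma. A superscript on $X$ indicates the variable on which the fields act.

\begin{lemma}\label{lem:metric}
Under Assumption~\ref{ass:sym}, the metric can be chosen so that $|X^x\rho+X^{x'}\rho|\le Cr\,|X^x\rho|$ for $x\in\overline O$ and $r$ small.
\end{lemma}

\begin{proof}
By compactness, finitely many of the fields in Assumption~\ref{ass:sym}, say $V_1,\dots,V_N$, span $TM$ near $\overline O$. Define the metric on covectors by $|P|^2=\sum_lP(V_l)^2$. Let $P(s)$, $s\in[0,1]$, be the momentum along the geodesic from $x'$ to $x$. Then $|P(s)|=r$, $P(1)=D_x\rho$ and $P(0)=-D_{x'}\rho$. For $p_i(s)=P(s)(X_i)$, Hamilton's equations give
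\[
\dot p_i=\sum_lP(V_l)\,P([V_l,X_i])=\sum_{l,j}P(V_l)\,c^l_{ij}\,p_j.
\]
Thus $|\dot p|\le Cr|p|$, and Gr\"onwall's inequality proves the claim.
\end{proof}

For the horizontal move, given $\delta>0$ and $\Lambda\ge1$, we define for $h\in\bR^m$ with $|h|<\delta$
\[
\psi(h):=\int_0^{|h|}\frac{\Lambda s\,\dd s}{\log(\delta/s)},\qquad a=a(h):=\frac{\Lambda}{\log(\delta/|h|)},\qquad a(0):=0.
\]
The function $\psi$ is non-negative, of class $C^2$, and tends to infinity as $|h|\to\delta$. It satisfies
\begin{equation}\label{eq:psi}
D\psi(h)=ah,\qquad D^2\psi(h)\le\left(a+a^2/\Lambda\right)I.
\end{equation}
The cancellation we need is the following.

\begin{lemma}\label{lem:cayley}
Let $\Omega$ be an antisymmetric matrix and let $a>0$. Then $R_0=(a-\Omega)(a+\Omega)^{-1}$ is orthogonal, $|I-R_0|\le2|\Omega|/a$, and
\[
a|\zeta-R_0\zeta|^2+2\ip{\Omega\zeta}{R_0\zeta}=0\qquad\text{for all }\zeta\in\bR^m.
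\]
\end{lemma}

\begin{proof}
For every vector $e$ we have $|(a\pm\Omega)e|^2=a^2|e|^2+|\Omega e|^2$. Writing $\zeta=(a+\Omega)e$, we get $R_0\zeta=(a-\Omega)e$, $\zeta-R_0\zeta=2\Omega e$ and $\ip{\Omega\zeta}{R_0\zeta}=-2a|\Omega e|^2$. All three claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Suppose that the conclusion fails. Then, for some $\sigma>0$, the function $u-v-\sigma/(T-t)$ has a positive maximum $\Phi_0$, which is attained only in $O\times(0,T)$. Fix $\eta\in(0,1)$. For small $\eps>0$ we choose
\[
\text{in case (I):}\quad\delta=\eps^2,\ \ L=\eps^{-1/2};\qquad\qquad\text{in case (II):}\quad\delta=\eps^{2/3},\ \ L=2L_0+1,
\]
where $L_0$ is the Lipschitz constant. In both cases we take $\Lambda=L^2/\eta$. The constants $C$ below are independent of $\eps$ and $\eta$.

\smallskip
\emph{Localization.} Let $(x,y,h,t)$ be a maximum point of
\[
u(x,t)-v(y,t)-\varphi(x,y,h)-\frac{\sigma}{T-t},\qquad\varphi(x,y,h):=\frac{\rho(x,e^{hX}y)}{\eps}+\psi(h),
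\]
over $x,y\in\overline O$, $|h|<\delta$ and $t\in[0,T)$. Put $x'=e^{hX}y$ and $r=\dist(x,x')$. The maximum is at least $\Phi_0$, so $r^2/\eps$ is bounded. Along a sequence $\eps\to0$, the points $x,x',y$ then have a common limit $\bar x$, and $t\to\bar t<T$. Since $\psi\ge0$, semicontinuity gives
\[
\Phi_0+\limsup\frac{r^2}{2\eps}\le u(\bar x,\bar t)-v(\bar x,\bar t)-\frac\sigma{T-\bar t}\le\Phi_0.
\]
Hence $(\bar x,\bar t)\in O\times(0,T)$ and
\[
E:=(r^2+\delta^2)/\eps\longrightarrow0.
\]
From now on $\eps$ is small and we work in a chart around $\bar x$.

The covectors $P=D_x\rho/\eps$ and $P'=-D_{x'}\rho/\eps$ have norm $r/\eps\le L$. In case (I) this follows from $E\to0$. In case (II) it holds because $P$ is a superdifferential of $u(\cdot,t)$, while the pull-back of $P'$ by $e^{hX}$ is a subdifferential of $v(\cdot,t)$.

\smallskip
\emph{First order terms.} Define
\[
p:=X^x\varphi=(P(X_i))_i,\qquad p':=(P'(X_i))_i,\qquad q:=-X^y\varphi,\qquad\Omega_{ij}:=\tfrac12P'([X_j,X_i]).
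\]
The matrix $\Omega$ is antisymmetric and $|\Omega|\le Cr/\eps\le CL$. At the point $x'$ we have
\[
(e^{hX})_*X_i=X_i-[hX,X_i]+O(|h|^2),
\]
\[
\partial_{h_i}e^{hX}y=\int_0^1(e^{shX})_*X_i\,\dd s=X_i-\tfrac12[hX,X_i]+O(|h|^2).
\]
Apply $P'$ to both identities. The first left-hand side gives $q_i$. The second one gives $ah_i$, because $D_h\varphi=0$. Therefore
\begin{equation}\label{eq:first}
|p'-(a+\Omega)h|+|q-(a-\Omega)h|\le CL|h|^2.
\end{equation}
We also have $|p-p'|\le Cr^2/\eps$ by \eqref{eq:rho}, and $|p'-q|\le Cr\delta/\eps$ by the first identity. Since $|q|\le Cr/\eps$, it follows that
\begin{equation}\label{eq:drift}
|\ip{b(x)}{p}-\ip{b(y)}{q}|\le CE.
\end{equation}

\smallskip
\emph{Second order terms.} Take $\xi,\zeta,\xi'$ in the closed unit ball of $\bR^m$ and consider the curves
\[
x(s)=e^{s\xi X}x,\qquad y(s)=e^{s\xi'X}y,\qquad h(s)=h+s(\zeta-\xi'),\qquad x'(s)=e^{h(s)X}y(s).
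\]
If $h=0$ and $f$ is smooth, the first two derivatives of $f(x'(s))$ at $s=0$ are $(\zeta X)f$ and $(\zeta X)^2f+[\xi'X,\zeta X]f$. By smooth dependence on $h$, in general we have at $s=0$
\[
|\dot x'-\dot x|+\big|\ddot x'-\ddot x-[\xi'X,\zeta X](x')\big|\le C\left(r+\delta+|\xi-\zeta|\right).
\]
Moreover, $-P'([\xi'X,\zeta X])=2\ip{\Omega\zeta}{\xi'}$. Using \eqref{eq:rho}, we obtain
\[
\frac1\eps\frac{\dd^2}{\dd s^2}\Big|_{s=0}\rho\big(x(s),x'(s)\big)\le2\ip{\Omega\zeta}{\xi'}+CE+\frac C\eps|\xi-\zeta|^2.
\]
Lemma~\ref{lem:sums}, together with \eqref{eq:psi} and \eqref{eq:drift}, now provides symmetric matrices $A,B$ such that
\begin{equation}\label{eq:visc}
\sigma/T^2\le F^*(p,A)-F_*(q,B)+CE
\end{equation}
and
\begin{equation}\label{eq:second}
\ip{A\xi}{\xi}-\ip{B\xi'}{\xi'}\le\Big(a+\frac{a^2}\Lambda\Big)|\zeta-\xi'|^2+2\ip{\Omega\zeta}{\xi'}+\frac C\eps|\xi-\zeta|^2+CE+\eta.
\end{equation}
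We distinguish two regimes.

\smallskip
\emph{The regime $a<\eta$.} In \eqref{eq:second} take first $\zeta=\xi$ and $\xi'=0$, and then $\xi=\zeta=0$. We find that $A$ and $-B$ are at most $(3\eta+CE)I$. Whatever $p$ and $q$ are, \eqref{eq:visc} gives $\sigma/T^2\le C(\eta+E)$.

\smallskip
\emph{The regime $a\ge\eta$.} Here $|h|\ge\delta e^{-\Lambda/\eta}$. Put $\tilde p=p'$ in case (I) and $\tilde p=p$ in case (II). By \eqref{eq:first} and the bound on $p-p'$,
\[
|\tilde p-(a+\Omega)h|+|q-(a-\Omega)h|\le\gamma|h|,
\]
where $\gamma=CL\delta$ in case (I) and $\gamma=C(L\delta+L^2\eps\delta^{-1}e^{\Lambda/\eta})$ in case (II). Our choice of parameters gives $L\gamma\to0$ in both cases. As $|(a\pm\Omega)h|\ge a|h|$, the vectors $\tilde p$ and $q$ are non-zero.

If $e\ne0$ and $|e'-e|\le|e|/2$, there is an orthogonal matrix within $C|e'-e|/|e|$ of the identity that maps the direction of $e$ to the direction of $e'$. The matrix $R_0$ of Lemma~\ref{lem:cayley} maps $(a+\Omega)h$ to $(a-\Omega)h$. Composing it with two such matrices, we get an orthogonal $R$ with $R\tilde p$ parallel to $q$ and $|R-R_0|\le C\gamma/a$.

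Similarly, $p\ne0$ and there is an orthogonal $R_1$ with $R_1p$ parallel to $\tilde p$ and $|R_1-I|\le Cr$. In case (I) this follows from Lemma~\ref{lem:metric}, and in case (II) we take $R_1=I$.

For a unit vector $\xi$, apply \eqref{eq:second} with $\zeta=R_1\xi$ and $\xi'=R\zeta$. By Lemma~\ref{lem:cayley},
\[
a|\zeta-\xi'|^2+2\ip{\Omega\zeta}{\xi'}\le C\,\frac{L\gamma+\gamma^2}{a},\qquad\frac{a^2}\Lambda|\zeta-\xi'|^2\le C\,\frac{(L+\gamma)^2}{\Lambda}\le C\eta,
\]
while $|\xi-\zeta|^2/\eps\le CE$. As $\xi$ runs through an orthonormal basis of $p^\perp$, the vector $\xi'$ runs through an orthonormal basis of $q^\perp$. Summing and using \eqref{eq:visc}, we get
\[
\sigma/T^2\le C\left(\eta+E+(L\gamma+\gamma^2)/\eta\right).
\]

In either regime, letting $\eps\to0$ gives $\sigma/T^2\le C\eta$. Since $\eta$ was arbitrary, this is a contradiction.
\end{proof}

\begin{remark}
The proof tolerates a mismatch between $p$ and $p'$ only if it is small relative to $|p|$, or exponentially small in $\Lambda/\eta$. This logarithmic sensitivity is the one exploited in Section~\ref{sect:proofs}, where a perturbation of size $g$ produces a velocity of size $1/\log(1/g)$.
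\end{remark}

\appendix

\section{Appendix: Viscosity solutions and parabolic equations}\label{app:tools}

\paragraph{Quasilinear equations.} We use the following classical facts \cite{Li96} about $w_t=\mathsf a(x,w,w_x)w_{xx}+\mathsf b(x,w,w_x)$, where $\mathsf a>0$ and $\mathsf b$ are smooth.
\begin{enumerate}[(P1)]
\item If the coefficients are periodic in $x$, a smooth periodic datum has a unique maximal smooth periodic solution. It depends smoothly on parameters in the datum, and ordered data give ordered solutions. It is global if $w$ and $w_x$ stay bounded on bounded time intervals.
\item Suppose that $w$ and $w_x$ are bounded on a rectangle. Then all derivatives of $w$ are bounded on compact subsets, in terms of these bounds, a positive lower bound for $\mathsf a$, and the derivatives of $\mathsf a,\mathsf b$ near the range of $(x,w,w_x)$.
\item If two ordered smooth solutions on $I\times(t_1,t_0]$, with $I$ an open interval, agree at a point of $I\times\{t_0\}$, then they coincide.
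\end{enumerate}

\paragraph{Viscosity solutions.} The next two facts are standard for equations defined through semicontinuous envelopes, see \cite{CGG91} and \cite[Sects.~4, 6 and 9]{CIL92}. Their proofs are local, and thus apply on manifolds.
\begin{enumerate}[(V1)]
\item If $(X^n,b^n)\to(X,b)$ in $C^\infty$, a locally uniform limit of viscosity solutions for $(X^n,b^n)$ is a viscosity solution for $(X,b)$.
\item (Perron's method.) Suppose that the comparison principle holds, and that a continuous subsolution and a continuous supersolution have the same datum. Then there is a viscosity solution with that datum.
\end{enumerate}
Finally, we put the theorem on sums in the form needed in Section~\ref{sect:comparison}.

\begin{lemma}\label{lem:sums}
Let $u$ be a subsolution, $v$ a supersolution and $\varphi$ a function of class $C^2$. Suppose that $u(x,t)-v(y,t)-\varphi(x,y,h)-\sigma/(T-t)$ has an interior local maximum at $(x,y,h,t)$, and set $p=X^x\varphi$, $q=-X^y\varphi$. For every $\eta>0$ there are symmetric matrices $A,B$ such that
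\[
\frac{\sigma}{(T-t)^2}\le F^*(p,A)-F_*(q,B)+\ip{b(x)}{p}-\ip{b(y)}{q}
\]
and, for all $\xi,\xi',l\in\bR^m$ of norm at most $2$,
\[
\ip{A\xi}{\xi}-\ip{B\xi'}{\xi'}\le\frac{\dd^2}{\dd s^2}\Big|_{s=0}\varphi\big(e^{s\xi X}x,\,e^{s\xi'X}y,\,h+sl\big)+\eta.
\]
\end{lemma}

\begin{proof}
In local coordinates, apply \cite[Thm.~8.3]{CIL92} to $u$, to $-v$ and to the zero function of $h$. The bound on time derivatives required there holds because $F$ is locally bounded. For every $\kappa>0$ we obtain $(\alpha,D_x\varphi,\mathbf A)$ in the closed parabolic superjet of $u$, $(\alpha',-D_y\varphi,\mathbf B)$ in the closed parabolic subjet of $v$, and a matrix $\mathbf C\ge0$, such that
\[
\alpha-\alpha'=\frac\sigma{(T-t)^2},\qquad\operatorname{diag}(\mathbf A,-\mathbf B,\mathbf C)\le D^2\varphi+\kappa(D^2\varphi)^2.
\]
Denote by dots the derivatives at $s=0$ of the curves in the statement. The horizontal Hessians of the two jets are given by
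\[
\ip{A\xi}{\xi}=\ip{\mathbf A\dot x}{\dot x}+D_x\varphi\cdot\ddot x,\qquad\ip{B\xi'}{\xi'}=\ip{\mathbf B\dot y}{\dot y}-D_y\varphi\cdot\ddot y.
\]
Subtracting the two viscosity inequalities gives the first claim. Testing the matrix inequality on $(\dot x,\dot y,l)$, with $\kappa$ small, gives the second.
\end{proof}

\section{Appendix: Concentration of area on the Cantor set}\label{app:cantor}

\paragraph{Proof of Lemma~\ref{lem:cantor}.} Write $\Delta(z)=\dist(z,K)\le\pi$.

\smallskip
\emph{Smoothness.} Off $K$, formula \eqref{eq:g} gives $|g^{(j)}|\le C_j\Delta^{-5j/4}\exp(-\Delta^{-1/4})$. These bounds vanish faster than any power of $\Delta$. Hence $g$ is smooth and flat on $K$, and so is $g\mathbf 1_{\bR\setminus K_n}$. Since $\Delta\le3^{-n}$ on $K_n$, the same bounds show that $g_n\to g$ in $C^\infty$.

\smallskip
\emph{The bound on $\nu$.} Uniformly in $c\in(0,1]$, we have
\begin{equation}\label{eq:log}
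\int_0^{\pi/2}\frac{\dd x}{\sqrt{\sin^2x+c^2}}=\log\frac1c+O(1).
\end{equation}
Therefore $\int_0^{\pi/2}G^{-1}\dd x\le C\Delta^{-1/4}$. The function $\Delta^{-1/4}$ is locally in $L^{4/3}$, because
\[
\int_0^1\Delta^{-1/3}\,\dd z\le C\sum_{j\geq1}2^j3^{-2j/3}<\infty.
\]
By H\"older's inequality, the absolutely continuous part of $\nu$ gives mass at most $C|I|^{1/4}$ to $[0,\frac\pi2]\times I$. The singular part satisfies the same bound, since $\mu(I)\le C|I|^{\log2/\log3}$.

\smallskip
\emph{Convergence.} For $z\notin K_n$ we have $g_n\ge g$, so $G_n^{-1}\le G^{-1}$. As $K$ is negligible, dominated convergence shows that the restriction of $\nu_n$ to $\{z\notin K_n\}$ tends to $G^{-1}\dd x\,\dd z$. For $z\in K_n$ we have $g_n=\eps_n$. The restriction of $\nu_n$ to this set is thus the product of the two measures
\[
\frac{\dd x}{\log(1/\eps_n)\sqrt{\sin^2x+\eps_n^2}}\qquad\text{and}\qquad\tau\,(3/2)^n\,\mathbf 1_{K_n}(z)\,\dd z.
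\]
The first one tends to $\delta_0$ by \eqref{eq:log}, and the second one tends to $\tau\mu$. \qed

\end{document}
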